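\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}
\usepackage[margin=30truemm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}

\title[K-polystable degenerations are not unique]{K-polystable degenerations of polarized manifolds are not unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

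\begin{document}

\begin{abstract}
We construct a smooth K-semistable polarized fourfold that degenerates, through test configurations, to uncountably many pairwise non-isomorphic smooth K-polystable polarized fourfolds. Thus the uniqueness theorem of Li, Wang and Xu for Fano varieties does not extend to arbitrary polarizations. The same fourfold shows that K-polystability can be lost under
\begin{itemize}
\item a finite \'etale cover, and
\item an extension of the ground field.
\end{itemize}
The proof classifies all test configurations with vanishing Donaldson--Futaki invariant for certain $\PP^2$-bundles over the product of an elliptic curve and $\PP^1$.
\end{abstract}

\maketitle

\section{Introduction}

The ground field is $\C$ unless another one is named. K-stability and its variants have their classical meaning, defined by normal ample test configurations (Definition \ref{def:K}).

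\subsection{K-polystable degenerations}

In geometric invariant theory, the closure of a semistable orbit contains exactly one polystable orbit. This is why the points of the quotient are the polystable objects. The corresponding statement in K-stability is the following folklore conjecture. It is a necessary part of the expectation that K-semistable polarized varieties have a moduli space whose points are the K-polystable ones (cf.\ \cite{Od}).

\begin{conj}[Uniqueness of K-polystable degenerations]\label{conj}
Let $(X,L)$ be a K-semistable polarized variety. If two test configurations for $(X,L)$ have vanishing Donaldson--Futaki invariant and K-polystable central fibers, then these central fibers are isomorphic.
\end{conj}

For Fano varieties with the anticanonical polarization this is a theorem of Li, Wang and Xu \cite{LWX}, which Blum and Xu \cite{BX} extended to families over curves. For an arbitrary polarization, Chen and Sun \cite{CS} proved uniqueness among smooth central fibers that carry a constant scalar curvature K\"ahler (cscK) metric.

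K-polystability of Fano varieties has two further basic properties. It passes to finite crepant Galois covers, and it does not depend on the ground field (Liu--Zhu \cite{LZ}, Zhuang \cite{Zh}). Both come from results on equivariant K-stability. For manifolds with an arbitrary polarization, Tian and Zhang \cite{TZ} recently showed that K-semistability can be tested equivariantly for reductive groups, and they point out that their method does not reach K-polystability.

\subsection{Main results}

We disprove Conjecture \ref{conj}, with all varieties involved smooth.

\begin{thm}[$=$ Theorem \ref{thm:A}]\label{mt1}
There are a smooth K-semistable polarized fourfold $(X,L)$ and test configurations $(\mathcal X_w,\mathcal L_w)$ for it, indexed by $w\in\PP^1$, with the following properties.
\begin{enumerate}
\item $\mathcal X_w\to\mathbb A^1$ is smooth and $\DF(\mathcal X_w,\mathcal L_w)=0$.
\item The central fiber $(X_w,L_w)$ is K-polystable.
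\item Each isomorphism class of varieties contains $X_w$ for only finitely many $w$.
\end{enumerate}
\end{thm}

Consequently a moduli space for K-semistable polarized manifolds cannot distinguish the K-polystable ones, even if it is allowed to be non-separated (Corollary \ref{cor:moduli}). The other two properties fail for the same fourfold.

\begin{thm}[$=$ Theorem \ref{thm:B}]\label{mt2}
The fourfold $(X,L)$ is not K-polystable. However,
\begin{enumerate}
\item it is an \'etale Galois cover of degree four of a K-stable polarized manifold, and
\item it has a model over $\Q$ which is K-stable over $\Q$ and over $\R$.
\end{enumerate}
\end{thm}

These theorems concern classical K-polystability. They make no claim about its uniform version, which Trusiani \cite{Tr} showed to be equivalent to the existence of a cscK metric.

\subsection{The idea of the proof}

Our fourfolds are projective bundles $X_e=\PP(\E_e)$, where $\E_e$ is an extension of fixed bundles. The extension class $e$ is a linear map on a two-dimensional space $W$. If $e$ is injective, each line $w\subset W$ gives a degeneration to a class of rank one. All of these would have a common further degeneration, to $e=0$. We arrange that the limit of the polarization at $e=0$ is nef and big but not semiample, using Zariski's device of a non-torsion line bundle on an elliptic curve \cite{Za}. The common limit is then absent from the theory.

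The work is to prove that no other degeneration takes its place. We specialize the filtration of an arbitrary test configuration to the section ring at $e=0$. As in Codogni--Stoppa \cite{CoS}, this keeps the weight function but may lose finite generation. The result is a good filtration in the sense of Hattori \cite{Hat}, so it still has a Donaldson--Futaki invariant. We bound this invariant by counting weights. The count combines Donaldson's toric computation \cite{Do}, a form of Mumford's estimate for curves \cite{Mu}, and a polynomial that plays the role of the extremal polynomial of \cite{ACGT}. When the invariant vanishes, almost all weights are given by one linear form. Normality of the test configuration forces all weights to be given by it. We can then read off the test configuration from the sections that are linear in the fiber coordinates, up to a fixed factor.

\subsection{Structure of this paper}

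Section \ref{sec:2} collects definitions and three elementary lemmas. We construct the fourfolds in \S\ref{sec:constr}, prove their K-semistability in \S\ref{sec:ss}, and classify the case of equality in \S\ref{sec:class}. Theorems \ref{mt1} and \ref{mt2} are deduced in \S\ref{sec:A} and \S\ref{sec:B}.

\section{Preliminaries}\label{sec:2}

We write $\PP(\E)=\operatorname{Proj}\operatorname{Sym}\E$ and $R(X,L)=\bigoplus_{k\ge0}H^0(X,kL)$. For a graded ring $R$ we put $R^{(r)}=\bigoplus_{r\mid k}R_k$, keeping the original degrees.

\subsection{K-stability and filtrations}

Let $R$ be a graded domain with $R_0=\C$ and $\dim R_k=a_0k^n+a_1k^{n-1}+O(k^{n-2})$, where $a_0>0$. A \emph{filtration} $\F$ of $R^{(r)}$ is always decreasing, indexed by $\Z$, multiplicative and linearly bounded. Its \emph{weights} on $R_k$ are the integers $\lambda$, counted with multiplicity $\dim\F^\lambda R_k/\F^{\lambda+1}R_k$. Let $w(k)$ be their sum. Following \cite[\S2.2]{Hat}, we call $\F$ \emph{good} if $w(k)=b_0k^{n+1}+b_1k^n+O(k^{n-1})$, and then we set
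\[
\DF(\F)=2\,\frac{b_0a_1-b_1a_0}{a_0^2}.
\]

Let $(X,L)$ be a normal polarized variety and $R=R(X,L)$. Test configurations $(\mathcal X,\mathcal L)\to\mathbb A^1$ are assumed to be normal and ample. We identify two of them if only their linearizations differ. If $r\mathcal L$ is a line bundle, then
\begin{equation}\label{eq:rees}
\bigoplus_{r\mid k}H^0(\mathcal X,k\mathcal L)=\bigoplus_{r\mid k}\bigoplus_{\lambda\in\Z}t^{-\lambda}\F^\lambda R_k
\end{equation}
for a good filtration $\F$ of $R^{(r)}$. This filtration determines $(\mathcal X,\mathcal L)$, and $\DF(\mathcal X,\mathcal L)=\DF(\F)$; see \cite[\S\S2--3]{BHJ}. The ring \eqref{eq:rees} is a finitely generated normal domain, and its quotient by $t$ is $\gr_\F R^{(r)}$. Changing the linearization adds $\kappa k$ to all weights on $R_k$, for a constant $\kappa$.

\begin{de}\label{def:K}
$(X,L)$ is \emph{K-semistable} if $\DF\ge0$ for all test configurations. It is \emph{K-polystable} (resp.\ \emph{K-stable}) if moreover $\DF=0$ holds only for product (resp.\ trivial) test configurations. Over a subfield of $\C$ we make the same definitions, using the test configurations defined over that subfield.
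\end{de}

\subsection{Concave functions}

\begin{lem}\label{lem:fekete}
Let $\Delta\subset\R^n_{\ge0}$ be an $n$-dimensional polytope. Let $\Sigma\subset r\Z_{>0}\times\Z^n$ be a semigroup that generates the group $r\Z\times\Z^n$ and whose closed convex cone is the cone over $\{1\}\times\Delta$. Let $\lambda\colon\Sigma\to\R$ be superadditive, with $|\lambda(k,\gamma)|\le Ck$. Then there is a continuous concave function $G$ on $\Delta$ such that
\begin{enumerate}
\item $\lambda(k,\gamma)/k\to G(x)$ whenever $k\to\infty$ and $\gamma/k$ tends to an interior point $x$,
\item $\lambda(k,\gamma)\le kG(\gamma/k)$ for all $(k,\gamma)\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
The limit in (1) exists and is concave by Fekete's lemma in several variables \cite[\S3]{WN}. A bounded concave function on the interior of a polytope extends continuously to the polytope \cite[Theorem 10.3]{Ro}. If $\gamma/k$ is interior, (2) follows by taking multiples of $(k,\gamma)$. Otherwise, apply this case to $N(k,\gamma)+(k',\gamma')$ with $\gamma'/k'$ interior, and let $N\to\infty$.
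\end{proof}

\begin{lem}\label{lem:trap}
Let $g$ be continuous and concave on $[0,1]$. Then
\begin{align}
\frac1{d+1}\sum_{i=0}^dg(i/d)&\le\frac d{d+1}\int_0^1g+\frac{g(0)+g(1)}{2(d+1)}&&(d\ge1),\label{eq:trap1}\\
\frac1d\Bigl(g(0)+\sum_{i=2}^dg(i/d)\Bigr)&\le\int_0^1g-\frac{d-2}{2d^2}\bigl(g(0)-g(1)\bigr)&&(d\ge2).\label{eq:trap2}
\end{align}
\end{lem}

\begin{proof}
The trapezoidal rule underestimates $\int g$, which is \eqref{eq:trap1}. For \eqref{eq:trap2}, use also $g(1/d)\ge(1-1/d)g(0)+g(1)/d$.
\end{proof}

\subsection{Extensions on an elliptic curve}

\begin{lem}\label{lem:ell}
Let $0\to P\to E\to Q\to0$ be a non-split extension of line bundles on an elliptic curve $A$, with $\deg P=0$ and $\deg Q\ge3$. Then $E$ is ample. For each $a\in A$, the bundle $E\otimes\eta$ is globally generated at $a$ for all $\eta\in\operatorname{Pic}^0(A)$ with at most one exception.
\end{lem}

\begin{proof}
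Let $M$ be a quotient line bundle of $E$. If $P\to M$ is zero then $M=Q$. Otherwise $\deg M\ge0$, and equality would split the extension. So all quotient bundles of $E$ have positive degree, and $E$ is ample by Hartshorne's criterion \cite[Theorem 6.4.15]{Laz}.

If $E\otimes\eta$ is not generated at $a$, then $H^1(E\otimes\eta(-a))\neq0$. Serre duality gives a nonzero map $E\to\eta^{-1}(a)$. It is onto because its image has positive degree. Two such $\eta$ would embed $E$ in a rank two bundle of degree two, whereas $\deg E\ge3$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Construction of the fourfolds}\label{sec:constr}

Fix an elliptic curve $A$, a non-torsion line bundle $P$ of degree zero, a line bundle $Q$ of degree $\alpha\ge3$, and a two-dimensional vector space $W$. Put
\[
S=A\times\PP^1,\qquad H=H^1(A,P\otimes Q^{-1}),\qquad V_m=H^0(\PP^1,\OO(m)).
\]
We omit pullbacks from the notation, and $(m)$ after a sheaf on $S$ denotes the twist by $\OO_{\PP^1}(m)$. By the K\"unneth formula, a linear map $e\colon W\to H\otimes V_4$ is the class of an extension
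\begin{equation}\label{eq:ext}
0\to P(4)\to\E_e\to W\otimes Q\to0
\end{equation}
on $S$. For $p\in\PP^1$, evaluation at $p$ gives a map $e_p\colon W\to H$, defined up to a scalar. It is the class of the restriction of \eqref{eq:ext} to $A\times\{p\}$. For a line $w\subset W$, let $\E_{e,w}\subset\E_e$ be the preimage of $w\otimes Q$.

\begin{de}
We put $X_e=\PP(\E_e)$ and $L_e=\OO_{X_e}(5)\otimes\OO_{\PP^1}(1)$, and we write $\pi\colon X_e\to A$ for the projection. We call $e$ \emph{admissible} if $e\neq0$ and $\ker e_p=\ker e$ for all $p\in\PP^1$.
\end{de}

The numbers $4$ and $5$ are chosen so that the identity \eqref{eq:parts} below holds.

\subsubsection{Initial forms}

Choose bases $q_1,q_2$ of $W$ and $z_0,z_1$ of $V_1$. Let $x$ be the section of $\OO_{X_e}(1)\otimes P^{-1}(-4)$ given by \eqref{eq:ext}. Let $U\subset A$ be an affine open set on which $P$ and $Q$ are trivial. Then \eqref{eq:ext} splits over $U\times\PP^1$. After choosing a splitting, $\pi_*(kL_e)|_U$ is free on the monomials
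\begin{equation}\label{eq:mono}
x^{5k-j}\,q_1^{u_1}q_2^{u_2}\,z_0^{21k-4j-u_3}z_1^{u_3},\qquad j=u_1+u_2.
\end{equation}
Here $u=(u_1,u_2,u_3)$ runs over $k\Pi\cap\Z^3$, where
\[
\Pi=\{u\in\R^3_{\ge0}\mid u_1+u_2\le5,\ u_3\le21-4(u_1+u_2)\}.
\]
A change of splitting has the form
\begin{equation}\label{eq:change}
q_i\mapsto q_i+xh_i,\qquad h_i\in\OO(U)\otimes V_4.
\end{equation}
If $e(q_i)=0$, then $q_i\otimes Q$ has a unique lift to $\E_e$, and we always use this lift.

Order $\Z^3$ lexicographically, either by $(-j,u_3,u_2)$ (\emph{order I}) or by $(-j,u_2,u_3)$ (\emph{order II}). We call a choice of the two bases and of one of the two orders a \emph{frame}. The substitution \eqref{eq:change} adds only larger monomials to a given one. So the monomials with exponent $\ge u$ span a subbundle of $\pi_*(kL_e)$. The successive quotients are the line bundles $M_{k,j}=P^{5k-j}\otimes Q^j$. Since $P$ is not torsion, for $k\ge1$ and $0\le j\le5k$ we have
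\begin{equation}\label{eq:van}
H^1(A,M_{k,j})=0,\qquad h^0(A,M_{k,j})=\alpha j.
\end{equation}

Let $R=R(X_e,L_e)$. For $0\ne s\in R_k$, let $\nu(s)$ be the smallest exponent that occurs in $s$, and let $\ini(s)$ be its coefficient. Then $\ini(ss')=\ini(s)\ini(s')$. By \eqref{eq:van}, the associated graded ring of $\nu$ is
\[
B=\bigoplus_{k}\bigoplus_{u\in k\Pi\cap\Z^3}B_{k,u},\qquad B_{k,u}=H^0(A,M_{k,j}).
\]
For fixed $k$ and $j$, and with $y=j/k$, these spaces have total dimension
\begin{equation}\label{eq:n}
n(k,j)=\alpha j(j+1)(21k-4j+1)=\alpha\bigl(k^3p_0(y)+k^2p_1(y)+ky\bigr),
\end{equation}
where $p_0(y)=y^2(21-4y)$ and $p_1(y)=21y-3y^2$. Hence the first two coefficients of $\dim R_k$ are
\begin{equation}\label{eq:a}
a_0=\alpha\int_0^5p_0=250\alpha,\qquad a_1=\alpha\Bigl(\int_0^5p_1+\frac{p_0(5)}2\Bigr)=150\alpha.
\end{equation}

\begin{lem}\label{lem:ample}
If $e_p\ne0$ for all $p$, then $L_e$ is ample. If $e_p=0$ for some $p$, then $R^{(r)}$ is not finitely generated for any $r$.
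\end{lem}

\begin{proof}
$\E_e$ is an extension of nef bundles, so $\OO_{X_e}(1)$ is nef. Thus $L_e$ is nef, and it is big by \eqref{eq:a}.

If $e_p(w)\neq0$, then $\E_e|_{A\times\{p\}}$ is an extension of $Q$ by $\E_{e,w}|_{A\times\{p\}}$, and it is ample by Lemma \ref{lem:ell}. In the first case $\OO_{X_e}(1)$ is therefore ample over $\PP^1$. Since it is also nef, adding any positive multiple of $\OO_{\PP^1}(1)$ makes it ample.

If $e_p=0$, then $P$ is a quotient of $\E_e|_{A\times\{p\}}$. This gives a curve in $X_e$ on which $L_e$ restricts to $P^5$, so $L_e$ is not semiample. A nef and big line bundle with finitely generated section ring is semiample \cite[Theorem 2.3.15]{Laz}.
\end{proof}

\subsubsection{Monomial filtrations}

\begin{lem}\label{lem:mono}
Let $\xi,\mu_1,\mu_2,c$ be nonnegative integers such that $\mu_i\le\xi$ whenever $e(q_i)\ne0$. Put
\begin{equation}\label{eq:ell}
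\ell(k,u)=\xi(5k-j)+\mu_1u_1+\mu_2u_2+cu_3.
\end{equation}
Let $\G^\lambda R_k$ consist of the sections that involve only monomials with $\ell(k,u)\ge\lambda$. Then $\G$ is a filtration of $R$, independent of the local splittings, and the following hold.
\begin{enumerate}
\item $\dim\G^\lambda R_k=\sum_{\ell(k,u)\ge\lambda}\dim B_{k,u}$.
\item $\gr_\G R\cong R(X_{e'},L_{e'})$ for the following map $e'$. If $\mu_i\ne\xi$, then $e'(q_i)=0$. If $\mu_i=\xi$, then $e'(q_i)$ equals $e(q_i)$ when $c=0$, and equals the $z_0^4$-term of $e(q_i)$ when $c>0$.
\end{enumerate}
\end{lem}

\begin{proof}
The substitution \eqref{eq:change} occurs only when $e(q_i)\neq0$. It adds to $q_i$, of weight $\mu_i$, terms $xz_0^{4-m}z_1^m$ of weight $\xi+cm\ge\mu_i$. So the monomials of weight $\ge\lambda$ span a subbundle of $\pi_*(kL_e)$. The associated graded sheaf of algebras is glued by the terms with $\xi+cm=\mu_i$, and these form a cocycle for $e'$. All the subbundles and their quotients are iterated extensions of the $M_{k,j}$. By \eqref{eq:van}, taking global sections gives (1) and (2).
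\end{proof}

\begin{ex}\label{ex:tc}
Let $e$ be admissible and let $w\subset W$ be a line. Put $\mathcal S_w=\E_{e,w}$ if $e(w)\ne0$, and let $\mathcal S_w$ be the lift of $w\otimes Q$ if $e(w)=0$. For an integer $\mu>0$, filter $\E_e$ by giving weight $\mu$ to $\mathcal S_w$ and weight $0$ to the quotient. Projectivizing the Rees bundle gives the usual degeneration of a projective bundle (cf.\ \cite{RT}). It is a smooth family $\mathcal X_{w,\mu}\to\mathbb A^1$ with central fiber
\[
\PP(\mathcal S_w\oplus\E_e/\mathcal S_w).
\]
This fiber is $X_{e'}$ for an admissible $e'$ of rank one, whose image is $e(w)$ if $e(w)\neq0$. By Lemma \ref{lem:ample}, $\mathcal X_{w,\mu}$ is a test configuration for $(X_e,L_e)$.

Take $q_2\in w$. The filtration of $\mathcal X_{w,\mu}$ is that of Lemma \ref{lem:mono}, with $(\xi,\mu_1,\mu_2,c)$ equal to $(\mu,0,\mu,0)$ if $e(w)\neq0$ and to $(0,0,\mu,0)$ if $e(w)=0$. The sections of non-minimal weight are those vanishing on $\PP(\E_e/\mathcal S_w)$, so the test configuration determines $w$.

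If $e$ has rank one, then $\E_e=\E_{e,w'}\oplus(\ker e\otimes Q)$ for every line $w'\ne\ker e$. In this case every $\mathcal S_w$ is a direct summand, and every $\mathcal X_{w,\mu}$ is a product test configuration.
\end{ex}

\subsection{K-semistability}\label{sec:ss}

Fix a frame. A filtration $\F$ of $R^{(r)}$ induces a filtration of $B^{(r)}$ by
\[
\F^\lambda B_{k,u}=\{\ini(s)\mid s\in\F^\lambda R_k,\ \nu(s)=u\}\cup\{0\}.
\]
Its weights on $\bigoplus_uB_{k,u}$ are those of $\F$ on $R_k$. From now on, degrees are positive multiples of $r$.

\begin{prop}\label{prop:ss}
Let $\F$ be a good filtration of $R^{(r)}$.
\begin{enumerate}
\item $\DF(\F)\ge0$, and equality holds for the filtrations of Lemma \ref{lem:mono}.
\item If $\DF(\F)=0$, there is a linear form $\ell\colon r\Z\times\Z^3\to\Z$ such that all weights on $B_{k,u}$ are at most $\ell(k,u)$. In degree $k$, the inequality is strict for only $O(k^3)$ weights.
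\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. A concave function.}
Let $\lambda_0(k,u)\ge\dots\ge\lambda_{\alpha j-1}(k,u)$ be the weights on $B_{k,u}$. Nonzero spaces $V,V'$ of sections on $A$ satisfy $\dim VV'\ge\dim V+\dim V'-1$, as one sees from the orders of vanishing at a point. Hence $\lambda_i(k,u)$ is superadditive in $(k,u,i)$. Lemma \ref{lem:fekete} gives a continuous concave function $G$ on
\[
\Delta=\{(u,\zeta)\mid u\in\Pi,\ 0\le\zeta\le\alpha(u_1+u_2)\}.
\]
It is nonincreasing in $\zeta$, and $b_0=\int_\Delta G$ by bounded convergence. We have $\lambda_0(k,u)\le kG(u/k,0)$. We claim that
\begin{equation}\label{eq:shift}
\lambda_i(k,u)\le kG\bigl(u/k,(i+1)/k\bigr)\qquad\text{for }i\ge1.
\end{equation}

Put $\lambda=\lambda_i(k,u)$. The space $\F^\lambda B_{k,u}$ has dimension at least $i+1\ge2$. Since $A$ has genus one, its moving part has degree $\delta\ge i+1$. So it contains elements $g_0,g_1$ such that $\varphi=g_1/g_0$ has degree $\delta$. Choose $(k',u')$ with $u_1'+u_2'$ so large that $B_{k',u'}$ contains $\delta$ elements that are linearly independent over $\C(\varphi)$. Multiplying them by $g_0^mg_1^{N-m}$ for $0\le m\le N$ gives
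\[
\dim\F^{N\lambda-C}B_{Nk+k',Nu+u'}\ge(N+1)\delta>N(i+1),
\]
with $C$ independent of $N$. Thus $\lambda_{N(i+1)}(Nk+k',Nu+u')\ge N\lambda-C$. Lemma \ref{lem:fekete}(2) gives \eqref{eq:shift} as $N\to\infty$.

\smallskip
\emph{Step 2. Reduction to one variable.}
For $y\in[0,5]$ and $t\in[0,1]^3$, put
\[
\widetilde G(y,t)=G\bigl((1-t_1)y,\ t_1y,\ t_2(21-4y),\ t_3\alpha y\bigr),\qquad f(y)=\int_{[0,1]^3}\widetilde G(y,t)\,dt.
\]
The function $\widetilde G$ is concave in each of its four variables separately. So $f$ is continuous and concave, and a change of variables gives $b_0=\alpha\int_0^5p_0f$.

For $i=1,2$, let $\epsilon_i(y)$ be $f(y)$ minus the mean of $\widetilde G(y,\cdot)$ over the two faces $t_i\in\{0,1\}$. Let $\epsilon_3(y)$ be the mean over the face $t_3=0$ minus the mean over the face $t_3=1$. These three functions are continuous and nonnegative. Put
\[
\epsilon(y)=\frac{\epsilon_1(y)}y+\frac{\epsilon_2(y)}{21-4y}+\frac{\epsilon_3(y)}{2\alpha y}.
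\]

Fix $k$ and $j\ge1$, and let $y=j/k$. Bound the $n(k,j)$ corresponding weights by Step 1. Apply \eqref{eq:trap1} in $t_1$ with $d=j$, then \eqref{eq:trap1} in $t_2$ with $d=21k-4j$, and finally \eqref{eq:trap2} in $t_3$ with $d=\alpha j$. Since $21k-4j\ge j/5$, the mean of these weights is at most
\[
kf(y)-\epsilon(y)+O(k/j^2),
\]
uniformly in $k$ and $j$. By \eqref{eq:n}, summing over $j$ gives
\begin{equation}\label{eq:wle}
w(k)\le\sum_{j=0}^{5k}n(k,j)\,kf(j/k)-\alpha k^4\int_0^5p_0\epsilon+o(k^4).
\end{equation}
The function $f$ is absolutely continuous. The Euler--Maclaurin formula and the Riemann--Lebesgue lemma therefore give
\begin{equation}\label{eq:EM}
\sum_{j=0}^{5k}n(k,j)\,kf(j/k)=\alpha k^5\int_0^5p_0f+\alpha k^4\Bigl(\int_0^5p_1f+\frac{25}2f(5)\Bigr)+o(k^4).
\end{equation}

\smallskip
\emph{Step 3. Positivity.}
Consider
\[
\Theta(y)=\frac1{50}\,y^3(5-y)(35-6y)=\frac72y^3-\frac{13}{10}y^4+\frac3{25}y^5.
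\]
It is positive on $(0,5)$, and
\[
\Theta''=p_1-\tfrac35p_0,\qquad\Theta(0)=\Theta'(0)=\Theta(5)=0,\qquad\Theta'(5)=-\tfrac{25}2.
\]
Since $f$ is continuous and concave, $\Theta f'$ tends to zero at both endpoints. Integrating by parts twice, we obtain
\begin{equation}\label{eq:parts}
\frac35\int_0^5p_0f-\int_0^5p_1f-\frac{25}2f(5)=\int_{(0,5)}\Theta\,d(-f').
\end{equation}
Combining \eqref{eq:a} with \eqref{eq:wle}--\eqref{eq:parts} gives
\begin{equation}\label{eq:DF}
125\,\DF(\F)\ge\int_{(0,5)}\Theta\,d(-f')+\int_0^5p_0\epsilon\ge0.
\end{equation}

For any linear form $\ell$, the sum $w_\ell(k)=\sum_u\ell(k,u)\dim B_{k,u}$ is a polynomial in $k$. It equals the left side of \eqref{eq:EM} for an affine function $f$. By \eqref{eq:parts}, its second coefficient is $3/5$ times its first. With Lemma \ref{lem:mono}(1), this completes the proof of (1).

\smallskip
\emph{Step 4. The case of equality.}
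Suppose that $\DF(\F)=0$. By \eqref{eq:DF}, $f$ is affine and $\epsilon_1=\epsilon_2=\epsilon_3=0$. Hence $G$ does not depend on $\zeta$, and $\widetilde G$ is affine in each of $y,t_1,t_2$. So each interior point of $\Pi$ lies inside three segments, with independent directions, on which $G$ is affine. A supporting affine function at that point agrees with $G$ on these segments, and by concavity on their convex hull. Thus $G$ is affine.

Put $\ell(k,u)=kG(u/k)$. All weights on $B_{k,u}$ are at most $\ell(k,u)$. The functions $w$ and $w_\ell$ have the same leading coefficient, and for both the second coefficient is $3/5$ of it. Hence $w_\ell(k)-w(k)=O(k^3)$. The weights are integers, so
\[
\sum_u\operatorname{dist}\bigl(\ell(k,u),\Z\bigr)\dim B_{k,u}=O(k^3).
\]
Suppose that $\ell$ took a non-integral value on one of the four standard generators of $r\Z\times\Z^3$. Of two points differing by that generator, one would have $\operatorname{dist}(\ell,\Z)$ bounded below. The sums in degrees $k$ and $k+r$ would then add up to at least a positive multiple of $k^4$. So $\ell$ is integral. Each strict inequality now contributes at least $1$ to $w_\ell(k)-w(k)$, which proves (2).
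\end{proof}

\subsection{Test configurations with vanishing invariant}\label{sec:class}

In this subsection $e$ is admissible, and $\F$ is the filtration of a test configuration for $(X_e,L_e)$ with $\DF=0$. For $0\neq s\in R_k$, let $v(s)$ be the largest $\lambda$ with $s\in\F^\lambda R_k$. We first remove the exceptional weights in Proposition \ref{prop:ss}(2).

\begin{lem}\label{lem:exact}
The ring $R'=\gr_\F R^{(r)}$ is a domain. For any frame, all weights on $B_{k,u}$ are equal to $\ell(k,u)$, where $\ell$ is the linear form of Proposition \ref{prop:ss}(2).
\end{lem}

\begin{proof}
Write $R'_{k,\lambda}=\F^\lambda R_k/\F^{\lambda+1}R_k$. Elements of $R'$ are taken to be homogeneous in both $k$ and $\lambda$. For $0\ne\sigma\in R'_{k,\lambda}$, let $\nu'(\sigma)$ be the largest value of $\nu$ on a lift of $\sigma$. This defines a filtration of $R'_{k,\lambda}$ indexed by the ordered group $\Z^3$, and
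\begin{equation}\label{eq:swap}
\gr^u_{\nu'}R'_{k,\lambda}=\F^\lambda B_{k,u}/\F^{\lambda+1}B_{k,u}.
\end{equation}
We have $\nu'(\sigma\tau)\ge\nu'(\sigma)+\nu'(\tau)$ whenever $\sigma\tau\ne0$.

Call $\sigma$ \emph{sharp} if $\lambda=\ell(k,u)$ for $u=\nu'(\sigma)$. In that case $\F^{\lambda+1}B_{k,u}=0$, so \eqref{eq:swap} assigns to $\sigma$ a nonzero element $\ini(\sigma)\in B_{k,u}$. Since $B$ is a domain, a product of sharp elements is nonzero and sharp, and $\ini$ is multiplicative on them.

Let $c_k=O(k^3)$ be the number of exceptional weights in degree $k$. By \eqref{eq:swap}, a $\nu'$-compatible basis of a graded subspace of $R'_k$ has at most $c_k$ members that are not sharp. We must show that every nonzero element is sharp.

\smallskip
\emph{Step 1. $R'$ is a domain.}
The ring $R'$ is the quotient of the normal domain \eqref{eq:rees} by $t$. So all its associated primes have dimension five. For $\sigma\ne0$, the ideal $\sigma R'$ therefore has dimension greater than $c_k$ in some large degree $k$, and it contains a sharp element. A product of two sharp elements is nonzero, so $R'$ is a domain.

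\smallskip
\emph{Step 2. Initial forms of arbitrary elements.}
Let $0\neq\sigma\in R'_{k,\lambda}$, and let $l$ satisfy
\begin{equation}\label{eq:l}
\dim R_l>c_l+c_{l+k}.
\end{equation}
Two filtrations of a vector space have a common compatible basis. Apply this to $\tau\mapsto\nu'(\tau)$ and $\tau\mapsto\nu'(\sigma\tau)$ on each $R'_{l,\lambda'}$. By \eqref{eq:l}, there is $\tau\in R'_l$ such that $\tau$ and $\sigma\tau$ are both sharp. Define
\[
\bar\nu(\sigma)=\nu'(\sigma\tau)-\nu'(\tau),\qquad\ini(\sigma)=\ini(\sigma\tau)/\ini(\tau).
\]
Multiplicativity on sharp elements shows that these do not depend on $\tau$, that $\bar\nu$ is additive on products, and that $\ini$ is multiplicative. Moreover
\begin{equation}\label{eq:bar}
\bar\nu(\sigma)\ge\nu'(\sigma),\qquad\ell(k,\bar\nu(\sigma))=\lambda.
\end{equation}

So far $\ini(\sigma)$ is only a rational section of a line bundle on $A$. Apply the construction to $\sigma^N$. Then \eqref{eq:l} holds for some $l=O(N^{3/4})$. It follows that $N\bar\nu(\sigma)\in(Nk+l)\Pi-l\Pi$, and that the poles of $\ini(\sigma)^N$ have total degree at most $5\alpha l$. Letting $N\to\infty$, we find $\bar\nu(\sigma)\in k\Pi$ and $\ini(\sigma)\in B_{k,\bar\nu(\sigma)}$.

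\smallskip
\emph{Step 3. A dimension count.}
For finitely many elements $\sigma$ one can use the same $\tau$, namely the product of the individual ones. Hence $\bar\nu$ defines a filtration of each $R'_{k,\lambda}$, and $\ini$ embeds its graded piece of index $u$ linearly in $B_{k,u}$. By \eqref{eq:bar}, a given $u$ occurs for only one $\lambda$. Thus
\[
\dim\gr^u_{\bar\nu}R'_k\le\dim B_{k,u}=\dim\gr^u_{\nu'}R'_k.
\]
Both sides sum to $\dim R_k$, so equality holds for every $u$. Since $\bar\nu\ge\nu'$, the two filtrations coincide. By \eqref{eq:bar}, every nonzero element is sharp.
\end{proof}

\begin{thm}\label{thm:class}
Let $e$ be admissible. Then $(X_e,L_e)$ is K-semistable. Its nontrivial test configurations with $\DF=0$ are exactly the $\mathcal X_{w,\mu}$ of Example \ref{ex:tc}. In particular, $(X_e,L_e)$ is K-polystable if $e$ has rank one.
\end{thm}

\begin{proof}
In view of Proposition \ref{prop:ss}(1) and Example \ref{ex:tc}, it remains to identify $\F$. For every frame, Lemma \ref{lem:exact} gives the following.
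\begin{itemize}
\item[$(*)$] We have $v(s)\le\ell(k,\nu(s))$ for all $s\neq0$. Every nonzero element of $B_{k,u}$ is the initial form of a section $s$ with $v(s)=\ell(k,u)$. The weights of $\F$ on the subspace $\{\nu\ge u\}\subset R_k$ are the $\ell(k,u')$ for $u'\ge u$, with multiplicities $\dim B_{k,u'}$.
\end{itemize}

Since $R'$ is a domain, $v$ induces a $\Z$-valued valuation on $\C(X_e)$. For a nonzero section $s$ of any line bundle, let $\hat v(s)\ge0$ be the value of its local equation at the center of this valuation. Then $v(s)=\hat v(s)+\kappa k$ on $R_k$ for a constant $\kappa$. After changing the linearization we may assume that $\kappa=0$. Let $(a,p)\in S$ be the image of a closed point of the center.

\smallskip
\emph{Step 1. Linear forms.}
Put $U_k=H^0(S,\E_e\otimes P^{5k-1})$. The sheaf $P^{5k}(4)$ has no cohomology, so
\[
U_k\cong W\otimes H^0(A,M_{k,1}).
\]
Write $\theta(q,g)\in U_k$ for the element corresponding to $q\otimes g$, and $U_k(q)$ for the $\alpha$-dimensional space of all $\theta(q,g)$ with $q$ fixed. Put $m=21k-4$. The sections whose monomials all have $j\le1$ form the subspace
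\[
T_k=x^{5k-1}\cdot(U_k\otimes V_m)\subset R_k.
\]
The largest exponent with $B_{k,u}\ne0$ is $u^*=(0,1,m)$. Consider also
\[
T_k^*=x^{5k-1}U_k(q_2)z_1^m,\qquad T_k^{\mathrm I}=x^{5k-1}U_kz_1^m,\qquad T_k^{\mathrm{II}}=x^{5k-1}\bigl(U_k(q_2)\otimes V_1\bigr)z_1^{m-1}.
\]
The spaces $T_k$ and $T_k^*$ have the form $\{\nu\ge u\}$ for both orders. So does $T_k^{\mathrm I}$ for order I, with exponents $(1,0,m)$ and $u^*$. So does $T_k^{\mathrm{II}}$ for order II, with exponents $(0,1,m-1)$ and $u^*$.

For given bases, the two orders give the same form $\ell$. Indeed, by $(*)$, the number $\ell(k,0,1,m)$ is the weight on $T_k^*$, and $\ell(k,\frac12,\frac12,\frac m2)$ is the mean weight on $T_k$. As $k$ varies, these vectors span $\R^4$. Write
\[
\ell(k,u)=\ell_0k+\ell_1u_1+\ell_2u_2+cu_3.
\]

\smallskip
\emph{Step 2. Choice of the bases.}
An $\alpha$-dimensional subspace of $\C^2\otimes\C^\alpha$ contains a nonzero decomposable tensor, since the Segre variety has dimension $\alpha$ in $\PP^{2\alpha-1}$.

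By $(*)$ for $T_r^{\mathrm I}$ and any bases, the largest weight of $\hat v$ on $U_r$ has multiplicity at least $\alpha$. So it is attained at some $\theta(q,g)$, and we choose $q_2=q$. With this $q_2$, the same argument for $T_r^{\mathrm{II}}$ shows that the largest weight of $\hat v$ on $U_r(q_2)\otimes V_1$ is attained at some $\theta\otimes z$. We choose $z_1=z$. For the new bases, $\ell(r,u^*)$ is the largest weight on both $T_r^{\mathrm I}$ and $T_r^{\mathrm{II}}$. Hence
\begin{equation}\label{eq:signs}
\ell_1\le\ell_2,\qquad c\ge0.
\end{equation}

\smallskip
\emph{Step 3. The values of the coordinates.}
Let $s$ be a nonzero element of $T_k^{\mathrm I}$ or of $T_k^{\mathrm{II}}$, with the corresponding order. By $(*)$, it differs by an element of $T_k^*$ from a section of value $\ell(k,\nu(s))$. By \eqref{eq:signs}, the elements of $T_k^*$ have at least this value. Together with the upper bound in $(*)$, this gives $v(s)=\ell(k,\nu(s))$.

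It follows that $\hat v(z_1)-\hat v(z_0)=c$. As $z_0$ and $z_1$ have no common zero, $\hat v(z_0)=0$ and $\hat v(z_1)=c$. Put $\xi=\hat v(x)$ and $\mu_i=\ell_i+\xi$. For all nonzero $g\in H^0(A,M_{k,1})$ we obtain
\[
\hat v(\theta(q_i,g))=(\ell_0-5\xi)k+\mu_i.
\]

Suppose that $e(q_i)\ne0$, so that $e_p(q_i)\neq0$. The space $U_k(q_i)$ is the space of sections of $\E_{e,\C q_i}\otimes P^{5k-1}$. It restricts isomorphically onto the sections over $A\times\{p\}$, because both spaces equal $H^0(A,M_{k,1})$. By Lemma \ref{lem:ell}, it generates this bundle at $(a,p)$ for all $k$ with at most one exception. Near that point $x$ is then a combination of the $\theta(q_i,g)$ with regular coefficients. So
\[
0\le(\ell_0-5\xi)k+\mu_i\le\xi
\]
for all large $k$. Since $e\ne0$, this applies to at least one $i$, and therefore $\ell_0=5\xi$.

We conclude that $\ell$ has the form \eqref{eq:ell}, that $\hat v(\theta(q_i,g))=\mu_i$, and that $\mu_i\le\xi$ whenever $e(q_i)\neq0$.

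\smallskip
\emph{Step 4. Conclusion.}
Let $\G$ be the filtration of Lemma \ref{lem:mono} for these numbers. Choose $g$ with $g(a)\ne0$. The sections $\theta(q_i,g)/g$ give a splitting of \eqref{eq:ext} over a neighborhood of $a$. For this splitting, the monomial \eqref{eq:mono} has value $\ell(k,u)$. Hence $\G^\lambda R_k\subset\F^\lambda R_k$. The dimensions agree by Lemmas \ref{lem:mono}(1) and \ref{lem:exact}, so $\F=\G$ on $R^{(r)}$. The three fiber coordinates have no common zero, so $\min\{\xi,\mu_1,\mu_2\}=0$.

By Lemma \ref{lem:mono}(2), $R'\cong R(X_{e'},L_{e'})^{(r)}$. This ring is finitely generated, so $e'$ vanishes at no point of $\PP^1$, by Lemma \ref{lem:ample}. If $c>0$, then $e'$ would vanish at $z_0=0$. Thus $c=0$, and $\mu_i=\xi$ for some $i$ with $e(q_i)\ne0$. Recall that $\mu_1\le\mu_2$.
\begin{itemize}
\item If $e(q_2)\neq0$, then $\mu_1\le\mu_2\le\xi$. Hence $\mu_2=\xi$ and $\mu_1=0$.
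\item If $e(q_2)=0$, then $\xi=\mu_1\le\mu_2$. Hence $\xi=\mu_1=0$.
\end{itemize}
In both cases the test configuration is trivial if $\mu_2=0$, and is $\mathcal X_{\C q_2,\mu_2}$ otherwise.
\end{proof}

\subsection{Proof of Theorem \ref{mt1}}\label{sec:A}

Let $H_e\subset H$ be the image of the map $W\otimes V_4^*\to H$ defined by $e$. Let $\Lambda$ be the group of automorphisms of the curve $A$ that preserve the isomorphism class of $Q\otimes P^{-1}$. This line bundle is ample, so $\Lambda$ is finite. It acts on the set of subspaces of $H$.

\begin{lem}\label{lem:iso}
If $X_e\cong X_{e'}$, then $H_e$ and $H_{e'}$ lie in the same $\Lambda$-orbit.
\end{lem}

\begin{proof}
The fibers of $\pi$ are rational, so an isomorphism $\phi\colon X_e\to X_{e'}$ covers an automorphism $g$ of the curve $A$. Each fiber is $Y=\PP_{\PP^1}(\OO(4)\oplus\OO^{\oplus2})$. The primitive generators of its nef cone are $\OO_Y(1)$, which is big, and $\OO_{\PP^1}(1)$, which is not. Both are preserved by $\phi$. So $\phi^*\OO_{X_{e'}}(1)\cong\OO_{X_e}(1)\otimes M$ for a line bundle $M$ on $A$. Also $\phi$ preserves $\{x=0\}$, which cuts out on $Y$ the only member of $|\OO_Y(1)\otimes\OO_{\PP^1}(-4)|$.

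Now consider the extension
\[
0\to V_4\otimes P\to\pi_*\OO_{X_e}(1)\to W\otimes Q\to0
\]
on $A$, whose class is $e$. Its subbundle consists of the sections vanishing on $\{x=0\}$. Hence $\phi$ identifies its twist by $M$ with the pullback by $g$ of the corresponding extension for $e'$. This forces $g^*P\cong P\otimes M$ and $g^*Q\cong Q\otimes M$, so $g\in\Lambda$. The isomorphisms of the outer terms are constant matrices, and therefore $g^*H_{e'}=H_e$.
\end{proof}

We now fix the example. Its arithmetic features are needed only in \S\ref{sec:B}.

\begin{ex}\label{ex:main}
Let $A$ be the elliptic curve $Y^2=X^3-25X$ over $\Q$, with origin $o$. All points of $\Gamma=A[2]$ are rational. The point $a_*=(-4,6)$ has infinite order by the Nagell--Lutz theorem, since $2a_*$ has first coordinate $(41/12)^2$. Put $\bar P=\OO_A(a_*-o)$, and let $\mathcal Q$ be the non-split extension
\[
0\to\OO_A(o)\to\mathcal Q\to\OO_A(2o)\to0.
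\]
It is indecomposable, of rank two and degree three. Choose linearly independent classes $h_0,h_1$, defined over $\Q$, in the three-dimensional space $\operatorname{Ext}^1(\mathcal Q,\bar P)$. The class $h_0z_0^4+h_1z_1^4$ defines an extension $\bar\E$ of $\mathcal Q$ by $\bar P(4)$ on $S$. Put
\[
\bar X=\PP(\bar\E),\qquad\bar L=\OO_{\bar X}(5)\otimes\OO_{\PP^1}(1).
\]
Let $(X,L)$ be the pullback of $(\bar X,\bar L)$ by $[2]\colon A\to A$. Then $X\to\bar X$ is an \'etale $\Gamma$-cover, defined over $\Q$.

Over $\C$, the bundle $\mathcal End\,\mathcal Q$ is the sum of the four line bundles of order dividing two \cite[Lemma 22]{At}. Its pullback by $[2]$ is trivial. Hence $[2]^*\mathcal Q\cong W\otimes Q$ with $\dim W=2$ and $\deg Q=6$. Put $P=[2]^*\bar P$. Then $(X,L)=(X_e,L_e)$ with
\[
e=h_0z_0^4+h_1z_1^4,
\]
where $h_0$ and $h_1$ now denote the pulled-back classes, viewed as maps $W\to H$.

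The lines $w\subset W$ correspond to the line subbundles of degree six of $[2]^*\mathcal Q$. So $\Gamma$ acts on the projective line formed by them. This action has \emph{no fixed point}, because a fixed subbundle would descend to a line bundle of degree $6/4$.

Let $h$ be a nontrivial linear combination of $h_0$ and $h_1$. Pullback by $[2]$ is injective on $\operatorname{Ext}^1$, so $\ker h\ne W$. The kernel is $\Gamma$-invariant, so it is not a line. Thus every such $h$ is injective. In particular, $e$ is admissible and injective.
\end{ex}

\begin{thm}\label{thm:A}
The fourfold $(X,L)$ of Example \ref{ex:main} is K-semistable. For each line $w\subset W$, the test configuration $\mathcal X_w=\mathcal X_{w,1}$ is smooth over $\mathbb A^1$, has $\DF=0$, and has K-polystable central fiber $(X_w,L_w)$. Each isomorphism class of varieties contains $X_w$ for only finitely many $w$.
\end{thm}

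\begin{proof}
By Example \ref{ex:tc}, $X_w=X_{e'}$ for an admissible $e'$ of rank one with image $e(w)$. All but the last assertion follow from Theorem \ref{thm:class}, applied to $e$ and to $e'$.

The space $H_{e'}=h_0(w)+h_1(w)$ is two-dimensional, since no nontrivial combination of $h_0$ and $h_1$ kills $w$. So $w\mapsto H_{e'}$ is a morphism from $\PP^1$ to the Grassmannian of planes in $H$. If it were constant, we would have $h_0(W)=h_1(W)$. An eigenvector of $h_0^{-1}h_1$ would then be killed by a nontrivial combination. Hence the morphism has finite fibers. As $\Lambda$ is finite, Lemma \ref{lem:iso} finishes the proof.
\end{proof}

\begin{cor}\label{cor:moduli}
Let $M$ be a quasi-separated algebraic space, locally of finite type over $\C$. Suppose that $M$ receives a natural transformation from the functor of smooth families of K-semistable polarized fourfolds. Then uncountably many non-isomorphic K-polystable fourfolds are sent to one point of $M$.
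\end{cor}

\begin{proof}
The family $\mathcal X_w$ gives a morphism $\mathbb A^1\to M$. It sends every $t\neq0$ to the closed point defined by $(X,L)$, so it sends $0$ there too.
\end{proof}

\subsection{Proof of Theorem \ref{mt2}}\label{sec:B}

\begin{thm}\label{thm:B}
In Example \ref{ex:main}, $(X,L)$ is not K-polystable over $\C$, and the following hold.
\begin{enumerate}
\item $(\bar X,\bar L)$ is K-stable over $\C$.
\item $(X,L)$ has a model over $\Q$ which is K-stable over every subfield of $\R$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{thm:A}, some $X_w$ is not isomorphic to $X$. So $(X,L)$ is not K-polystable.

(1) We use the non-Archimedean Mabuchi functional $M^{\mathrm{NA}}$ of \cite[\S7.3]{BHJ}. It is given by the intersection formula for $\DF$, with the relative canonical divisor replaced by its logarithmic version along the reduced central fiber. It satisfies $M^{\mathrm{NA}}\le\DF$, with equality when the central fiber is reduced. A normalized base change $t\mapsto t^d$ multiplies it by $d$, and makes the central fiber reduced if $d$ is sufficiently divisible.

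Let $\bar{\mathcal X}$ be a test configuration for $(\bar X,\bar L)$. Let $\mathcal X$ be its normalization in $\C(X)(t^{1/d})$, with the pulled-back polarization and with $d$ sufficiently divisible. This is a $\Gamma$-equivariant test configuration for $(X,L)$ with reduced central fiber. The map $\mathcal X\to\bar{\mathcal X}$ is \'etale away from the central fiber. The logarithmic ramification formula gives
\[
0\le\DF(\mathcal X)=M^{\mathrm{NA}}(\mathcal X)=d\,M^{\mathrm{NA}}(\bar{\mathcal X})\le d\,\DF(\bar{\mathcal X}).
\]
Suppose that $\DF(\bar{\mathcal X})=0$. By Theorem \ref{thm:class}, $\mathcal X$ is trivial or equal to some $\mathcal X_{w,\mu}$. In the second case $w$ would be fixed by $\Gamma$, which is impossible. So $\mathcal X$ is trivial, and so is its finite quotient $\bar{\mathcal X}$.

(2) Complex conjugation $\iota$ acts antiholomorphically on the sphere of lines $w\subset W$, and it commutes with $\Gamma$. The action of $\Gamma$ on this sphere is faithful, because a cyclic group of M\"obius transformations has a fixed point. So $\iota$ and $\Gamma$ generate a group $(\Z/2)^3$ of conformal and anticonformal maps. Such a group is conjugate to the diagonal subgroup of $O(3)$, and hence contains an antipodal map. Thus there is $\gamma\in\Gamma$ such that $\iota\gamma$ fixes no line $w$.

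The line bundle $L$ is $\Gamma$-linearized over $\Q$. So $\iota\gamma$ is a descent datum on $(X,L)\otimes_\Q\Q(i)$, and it defines a polarized manifold $(X',L')$ over $\Q$. Consider a test configuration for $(X',L')$ over a subfield of $\R$. Its base change to $\C$ is a test configuration for $(X,L)$, with the same $\DF$, whose filtration is invariant under $\iota\gamma$. Hence $\DF\ge0$, and the base change is none of the $\mathcal X_{w,\mu}$. If $\DF=0$, Theorem \ref{thm:class} shows that the filtration is trivial up to a shift. The original test configuration is then trivial.
\end{proof}

\end{document}
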